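\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}

\title[Bounded solutions of the generalized Benjamin--Ono equation]
{Classification of the bounded solutions of the generalized Benjamin--Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all bounded solutions of $(-\Delta)^{1/2}u+u=|u|^p$ in $\R$, for every $p>1$. Up to translations they are the constants $0$ and $1$, the ground state, and exactly one periodic solution for each minimal period larger than $2\pi/(p-1)$. No symmetry, decay, periodicity or Morse index is assumed. This extends to all powers the theorem of Amick and Toland for the integrable case $p=2$. The proof attaches to each point of the upper half-plane the periodic solution which osculates a given solution there, and shows by a Liouville theorem that this choice does not depend on the point.
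\end{abstract}

\maketitle

\section{Introduction}

A basic question about equations involving the fractional Laplacian is how much of the local theory they retain. In dimension one the local theory is complete. The bounded solutions of $-u''=f(u)$ can be read off a phase portrait, and they are constant, monotone, homoclinic or periodic. For
\begin{equation}\label{gen}
(-\Delta)^s u=f(u)\quad\text{in }\R,\qquad 0<s<1,
\end{equation}
there is no initial value problem on which to build such a picture.

Solutions of the expected types have been constructed. In particular, Barrios, Garc\'ia-Meli\'an and Quaas \cite{BGQ} obtained periodic solutions by bifurcation and by variational methods, with power nonlinearities as their main examples. They point out the difficulty of finding all the solutions of those examples. Whether the local classification holds for \eqref{gen} is a question of Sol\`a-Morales, recorded by Cabr\'e, Csat\'o and Mas \cite{CCM}. These authors prove that periodic constrained minimizers are even and monotone in half a period, and ask about arbitrary periodic solutions. As they explain, a classification was available only for two integrable equations, both with $s=\frac12$: the Benjamin--Ono equation $f(u)=u^2-u$, treated by Amick and Toland \cite{AT}, and the Peierls--Nabarro equation, treated by Toland \cite{T}.

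In this work we answer these questions for the whole family
\begin{equation}\label{eq}
(-\Delta)^{1/2}u+u=|u|^p\quad\text{in }\R,\qquad p>1,
\end{equation}
which describes travelling waves of the generalized Benjamin--Ono equation. Let us call a \emph{wave} of half-period $\ell$ a positive, nonconstant, even, $2\ell$-periodic solution which is nonincreasing in $(0,\ell)$. Our first result provides a global branch of waves.

\begin{theorem}\label{th-branch}
Let $p>1$ and $\ell_0=\pi/(p-1)$. There is a smooth family of waves $u_\ell$ of half-period $\ell\in(\ell_0,\infty)$, which tends to $1$ as $\ell\to\ell_0$. The curves
$$\gamma_\ell=\{(u_\ell(x),u_\ell'(x)):x\in\R\}$$
are strictly nested and expand with $\ell$. The mean $a(\ell)$ of $u_\ell$ satisfies $a'<0$ and $a(\infty)=0$. The kernel of $(-\Delta)^{1/2}+1-pu_\ell^{p-1}$ on $2\ell$-periodic functions is spanned by $u_\ell'$.
\end{theorem}

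Let $u_\infty$ be the even ground state of \eqref{eq}, whose uniqueness is due to Frank and Lenzmann \cite{FL}; see also \cite{FLS}. Our main result is that the list is now complete.

\begin{theorem}\label{th-main}
Let $p>1$. Every bounded solution of \eqref{eq} is $0$, $1$, a translate of $u_\infty$, or a translate of $u_\ell$ for a unique $\ell>\ell_0$.
\end{theorem}

For $p\ne2$ the previous uniqueness results known to us concern decaying solutions, or the absence of nonconstant solutions of small period. After \cite{FL,FLS}, the Morse index assumption on decaying solutions was removed by Fall and Weth \cite{FW} for $p=2$, and by Jiang, Zeng and Zhou \cite{JZZ} in a range which for $s=\frac12$ is $p<3$. The main content of Theorem \ref{th-main} lies in the solutions which do not decay. For another equation of order one, the boundary Yamabe equation on a cylinder, a classification was recently obtained by Jin, Liao and Xiong \cite{JLX} and by Bogo \cite{B}. Their proofs use a spectral gap on the compact cross-section of the cylinder, which has no counterpart here.

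Let us describe the method. Let $\Phi$ be the holomorphic function in the upper half-plane whose real part extends $u$. Each wave satisfies a complex differential equation $\Phi=\mathcal F(a,\Phi')$, where $a$ is its mean and $\mathcal F$ is not explicit. For an arbitrary solution with positive infimum, we show that
\begin{equation}\label{osc}
\Phi(z)=\mathcal F(a(z),\Phi'(z))+ib(z)
\end{equation}
defines two real functions $a$ and $b$. Then $b$ solves an elliptic equation with an oblique boundary condition, and it has to be constant.

For $p=2$ one has $\mathcal F(a,g)=\sqrt{a^2-2ig}$, and one recovers the Riccati equation of \cite{AT}. The idea of comparing a solution at each point with the osculating member of a family of models goes back to Hopf, and has been developed by G\'alvez and Mira \cite{GM,M}. Here most of the work consists in proving that the waves form a suitable family. We use holomorphic functions throughout, and we make no claim for $s\neq\frac12$.

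\medskip

The shape of an arbitrary wave is studied in Section \ref{s-per}, and its linearization in Section \ref{s-lin}. Theorem \ref{th-branch} is proved in Section \ref{s-bif}. Sections \ref{s-glob} and \ref{s-zero} deal with solutions of positive and of zero infimum, and together they give Theorem \ref{th-main}. Section \ref{s-ex} contains some consequences.

\section{A periodic problem}\label{s-per}

We first fix notation for an arbitrary bounded solution. Put $D=(-\Delta)^{1/2}$, with symbol $|\xi|$, and $f(t)=t^p-t$. For $\lambda>0$ the kernel of $(D+\lambda)^{-1}$ is $K(\lambda x)$, where
\begin{equation}\label{K}
K(x)=\int_0^\infty e^{-\mu|x|}\,d\nu(\mu),\qquad d\nu=\frac{\mu\,d\mu}{\pi(1+\mu^2)}.
\end{equation}
This function is positive and has a logarithmic singularity at $0$. For $|x|\geq1$ it satisfies $K\le Cx^{-2}$ and $|K'|\ge c|x|^{-3}$.

For bounded $u$, equation \eqref{eq} is equivalent to $u=K*|u|^p$. Hence $u\equiv0$ or $u>0$, and $Du=f(u)$. By standard regularity (see \cite{CS}), $u$ is smooth and has bounded $C^{1,1/2}$ norm. If $m\le u\le M$ with $m>0$, all its derivatives are bounded in terms of $m$ and $M$.

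Let $u>0$, let $U$ be its bounded harmonic extension to $z=x+iy$, $y\ge0$, and let $\Phi=U+iV$ be holomorphic. We set
$$G=\Phi'=U_x-iU_y,\qquad \Pi=G/U=P+iQ,\qquad h=u''+ff'.$$
When no argument is shown, $f,f',f''$ are evaluated at $u$. A direct computation gives
\begin{equation}\label{Pi}
\Pi_y=i\Pi_x+i|\Pi|^2\quad\text{for }y\ge0,
\end{equation}
and on $y=0$ the equation gives
\begin{equation}\label{bd}
G=u'+if,\quad G'=u''+if'u',\quad Q=u^{p-1}-1,\quad Q_x=(p-1)(Q+1)P.
\end{equation}
Since $\IM G$ is the harmonic extension of $f(u)$, Jensen's inequality shows that, for nonconstant $u$,
\begin{equation}\label{jensen}
\Lambda:=\IM G-f(U)>0\quad\text{for }y>0.
\end{equation}
Moreover $-\Delta\Lambda=f''(U)|G|^2$, and on $y=0$ we have $\Lambda=0$ and $\Lambda_y=h$. By Hopf's lemma, $h>0$.

\medskip

In the rest of this section $u$ is a wave of half-period $\ell$. Let $k=\pi/\ell$ and $\zeta=e^{ikz}$. We regard periodic functions as functions on the closed unit disc $\overline{\mathbb D}$, although primes always denote derivatives in $z$ or $x$. The half-strip $0<x<\ell$, $y>0$ becomes the upper half-disc. We take $V$ odd in $x$, so that $\Phi=a+c_1\zeta+\cdots$ has real coefficients and $a$ is the mean of $u$.

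The following fact will be used several times. If $N$ is harmonic in the disc and odd in $x$, then $N/\IM\zeta$, rotated about the real axis, is harmonic in the unit ball of $\R^4$. So the maximum principle and Hopf's lemma apply to this quotient on all of $\overline{\mathbb D}$.

\begin{lemma}\label{l-basic}
On $\overline{\mathbb D}$ we have $U_x/\IM\zeta<0$ and $G/\zeta\ne0$. The function $S=G'/G=\sigma+i\kappa$ is holomorphic in the disc, equals $ik$ at the center, and $\sigma/\IM\zeta<0$ on $\overline{\mathbb D}$. On $y=0$,
\begin{gather}
\sigma=\frac{u'h}{|G|^2},\qquad \kappa=f'-\frac{fh}{|G|^2},\label{sk}\\
f\sigma_x+u'\kappa_x+h\kappa=f''u'^2.\label{sk2}
\end{gather}
\end{lemma}

\begin{proof}
The function $n=U_x/\IM\zeta$ is nonpositive, is not identically zero, and satisfies $n_y=(k-f')n$ on $y=0$. Hence $n<0$ on $\overline{\mathbb D}$. In particular $c_1>0$, $u'<0$ in $(0,\ell)$, and $U_{xx}(0,y)<0<U_{xx}(\ell,y)$.

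Since $U_{yy}=-U_{xx}$ and $U_y\to0$ as $y\to\infty$, we get $U_y(0,y)<0<U_y(\ell,y)$. Thus $G/\zeta\ne0$, and also $u(\ell)<1<u(0)$.

Formulas \eqref{sk} follow from \eqref{bd}, and the first one gives the sign of the odd harmonic function $\sigma$. Finally, $G'=SG$ means that $u''=\sigma u'-\kappa f$ and $f'u'=\sigma f+\kappa u'$. Differentiating the second identity and using the first one gives \eqref{sk2}.
\end{proof}

\begin{lemma}\label{l-h}
We have $h'\le0$ in $(0,\ell)$.
\end{lemma}

\begin{proof}
By Lemma \ref{l-basic}, $\varrho=\sigma/P$ is smooth, even and positive on $\overline{\mathbb D}$. We claim that
\begin{equation}\label{rho}
\varrho\ge\min\{1,p/2\}.
\end{equation}

From $\Delta\log U=-|\Pi|^2$ we get $\Delta P=-2|\Pi|^2(\sigma-P)$. Since $\sigma$ is harmonic, in the variable $\zeta$ we obtain
$$\Delta\varrho+2\frac{\nabla P}{P}\cdot\nabla\varrho=2\frac{|\partial_\zeta\Phi|^2}{U^2}\varrho(\varrho-1).$$
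At an interior minimum of $\varrho$ the left side is nonnegative. This includes minima on the real diameter, where the singular term tends to twice the transversal second derivative of $\varrho$. As $\partial_\zeta\Phi\neq0$, we find $\varrho\ge1$ at such a point.

On $y=0$ put $q=(p-1)u^{p-1}$. By \eqref{Pi}, \eqref{bd} and \eqref{sk},
$$h=\varrho u|\Pi|^2,\quad \kappa=q+(1-\varrho)Q,\quad P_y=-qP,\quad P_x=(\varrho-1)P^2-\kappa Q.$$
Since $\kappa_x=-\sigma_y$, dividing \eqref{sk2} by $u$ gives $Q\sigma_x-P\sigma_y=pqP^2-\kappa\varrho|\Pi|^2$. We insert $\sigma=\varrho P$ and the formulas above, and arrive at
$$\varrho_y-\frac QP\varrho_x=q\,(2\varrho-p).$$
At a boundary minimum $\varrho_y\ge0$. The second term on the left vanishes if $0<x<\ell$. At $x=0$ and $x=\ell$ it equals $-(Q/P_x)\varrho_{xx}$, which is nonnegative because $Q$ and $P_x$ have opposite signs there. Hence $\varrho\ge p/2$, and \eqref{rho} follows.

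Now $2\varrho+p-2>0$, so in the half-strip
$$-\Delta\Lambda_x=f''(U)|G|^2P\,(2\varrho+p-2)\le0.$$
As $\Lambda_x$ vanishes on the boundary and at infinity, $\Lambda_x\le0$. Therefore $h'=\Lambda_{xy}(\cdot,0)\le0$.
\end{proof}

The next two inequalities control the linearized problem.

\begin{lemma}\label{l-shape}
The function $\vartheta=f'/h$ satisfies $\vartheta'<0$ in $(0,\ell)$. Moreover, $\kappa>0$ on $\overline{\mathbb D}$.
\end{lemma}

\begin{proof}
We have $h^2\vartheta'=f''u'h-f'h'$. Where $f'<0$ this is negative by Lemma \ref{l-h}. So let $x_0\in(0,\ell)$ and $t_0=u(x_0)$ satisfy $f'(t_0)\ge0$. Denote by $f_0,f_0',f_0''$ the values at $t_0$, and set
$$\phi(t)=f_0''\,(f(t)-f_0)-f_0'\,(f'(t)-f_0').$$
The quotient $f'(t)/f''(t)=t(p-t^{1-p})/(p(p-1))$ is strictly increasing where it is nonnegative. Hence $\phi'(t)$ has the sign of $t-t_0$, and $\phi>0$ for $t\ne t_0$.

By \eqref{bd}, the odd harmonic function
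$$N=\IM\Big(\tfrac12f_0''G^2-f_0'G'+i(f_0'^2-f_0''f_0)G\Big)$$
has boundary values $u'\phi(u)$. These are nonpositive in $(0,\ell)$ and vanish at $x_0$. By Hopf's lemma,
$$0>N_y(x_0,0)=f''u'u''-f'u'''-f'^3u'=h^2\vartheta'(x_0).$$

For the second assertion, let $x_*\in(0,\ell)$ be the point where $u=1$. On $[0,x_*]$ consider $Z=|G|^2\kappa/f'=|G|^2-f/\vartheta$. Since $(|G|^2)'=2u'h$,
$$Z'=u'h+f\vartheta'/\vartheta^2\le0,\qquad Z(x_*)=u'(x_*)^2>0.$$
Thus $\kappa>0$ at the boundary points where $f\ge0$. If $\min\kappa\le0$, the harmonic function $\kappa$ is nonconstant and attains its minimum at a boundary point with $f<0$. There $\kappa_x=0$ and $\sigma_x=\kappa_y>0$, which contradicts \eqref{sk2}.
\end{proof}

\section{The linearized problem}\label{s-lin}

We keep the notation of the last section. The derivative of $\Phi$ along a smooth family of waves has the form
\begin{equation}\label{Om}
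\Omega=\Omega_0-\beta zG,\qquad \IM\Omega'=f'(u)\RE\Omega\quad\text{on }y=0.
\end{equation}
Here $\beta\in\R$, and $\Omega_0$ is a holomorphic function of $\zeta$ with real coefficients, smooth on $\overline{\mathbb D}$. For a family, $\beta=\dot\ell/\ell$ and $\Omega_0|_{\zeta=0}=\dot a$. The case $\beta=0$ corresponds to even periodic solutions of $Dw=f'(u)w$.

For any $\Omega$ as in \eqref{Om}, let $w=\RE\Omega(\cdot,0)$ and
$$\Xi=R+iI:=\frac{\Omega'}{S}-\Omega=\frac{\Omega_0'}S-\Omega_0-\beta\frac GS.$$
This is a holomorphic function of $\zeta$ with real coefficients, and
\begin{equation}\label{Xi0}
\Xi=-\Omega_0|_{\zeta=0}-\beta c_1\zeta+O(\zeta^2).
\end{equation}

\begin{lemma}\label{l-lin}
If $w\not\equiv0$, then $\beta\ne0$. If $\beta>0$, then $R>0$ and $\IM(\Xi S)>0$ on $\overline{\mathbb D}$, and $w'u'-wu''>0$ on $\R$.
\end{lemma}

\begin{proof}
On $y=0$ we have $\Omega'=w'+if'w$, and \eqref{bd} gives
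\begin{equation}\label{R}
R=\frac{h\,(w'u'-wu'')}{|G'|^2},\qquad \IM\frac{\Omega'}{G'}=-\vartheta R.
\end{equation}
Also $(\Omega'/G')'=\Xi'/G$. So differentiating the second identity in \eqref{R} yields
$$\frac{u'I_x-fR_x}{|G|^2}=-(\vartheta R)'.$$
We multiply by $h$ and use \eqref{sk} and the Cauchy--Riemann equations. With $\chi=-h\vartheta'$, which is positive in $(0,\ell)$, we get
\begin{equation}\label{obl}
\kappa R_x-\sigma R_y=\chi R,\qquad \sigma I_x+\kappa I_y=\chi R\qquad\text{on }y=0.
\end{equation}

If $R$ is constant, then $R=0$ by \eqref{obl}. In that case $w$ is a multiple of $u'$ on $(0,\ell)$ by \eqref{R}. Since $w'(0)=0\ne u''(0)$, we get $w\equiv0$.

Suppose that $R$ is not constant. At a boundary maximum $R_y<0$, and at a boundary minimum $R_y>0$. Since $\sigma<0$ in $(0,\ell)$, \eqref{obl} excludes a nonnegative maximum and a nonpositive minimum in that interval. They are also excluded at $x=0$, where dividing \eqref{obl} by $x$ gives
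$$\kappa R_{xx}-\sigma_xR_y=\chi'R,\qquad \sigma_x<0\le\chi'.$$
The maximum and the minimum cannot both be attained at $x=\ell$. Therefore $R$ has a strict sign on $\overline{\mathbb D}$. After changing the sign of $\Omega$ if necessary, we assume $R>0$.

The function $I$ vanishes on the real diameter. A positive maximum of $I$ in the upper half-disc would lie on the arc, with $I_x=0$ and $I_y\le0$. This contradicts \eqref{obl}, which also shows that $I\not\equiv0$. Hence $I/\IM\zeta<0$ in the open disc, and \eqref{Xi0} gives $\beta>0$. Finally $I\sigma\ge0$, so $\IM(\Xi S)=R\kappa+I\sigma>0$.
\end{proof}

\section{Existence of periodic solutions: a global branch}\label{s-bif}

We start with an estimate for long waves.

\begin{lemma}\label{l-long}
For waves of large half-period $\ell$ we have $\int_{-\ell}^\ell u^p=\int_{-\ell}^\ell u\le C$. Moreover, as $\ell\to\infty$,
$$\frac\Phi a\to\frac{1+\zeta}{1-\zeta}\quad\text{locally uniformly in }|\zeta|<1.$$
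\end{lemma}

\begin{proof}
Fix $\theta\in(1/p,1)$ and suppose that $u^{p-1}\ge\theta$ on $(0,r)$, with $r\le\ell$. Apply Green's identity to $-U_x\geq0$ and $e^{-\pi y/r}\sin(\pi x/r)$ in $(0,r)\times(0,\infty)$. It gives
$$\int_0^r|u'|\sin(\pi x/r)\,(f'-\pi/r)\,dx\le0,$$
so $r\le\pi/(p\theta-1)$. Hence there is $r$, independent of $\ell$, such that $u^{p-1}\le\theta$ on $[r,\ell]$.

Let $m_\ell=\int_{-r}^ru^p$. From $1>u(r)\ge K(2r)m_\ell$ we get $m_\ell\le C$. Also $(D+1-\theta)u\le u^p1_{[-r,r]+2\ell\mathbb Z}$. Integrating this inequality, and then inverting the operator, we find
$$m_\ell\le\int_{-\ell}^\ell u^p=\int_{-\ell}^\ell u\le\frac{m_\ell}{1-\theta},\qquad u(x)\le\frac{Cm_\ell}{x^2}\quad\text{for }2r\le x\le\ell.$$
So the probability measures on the circle with density $u/a$ converge to the Dirac mass at $\zeta=1$. The lemma follows from Poisson's formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-branch}]
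We write $u(x)=v(kx)$, so that $kDv=f(v)$ with $v$ even and $2\pi$-periodic. The theorem of Crandall and Rabinowitz on bifurcation from a simple eigenvalue \cite{CR} gives a smooth curve of solutions
$$k=k(\tau),\quad k(0)=p-1,\qquad v=1+\tau\cos x+O(\tau^2),$$
where $\tau$ is the first cosine coefficient of $v$. For small $\tau>0$ these are waves. Apply Lemma \ref{l-lin} to $\pm\partial_\tau\Phi$. Since $\partial_\tau u(0)>0>u''(0)$, we obtain $d\ell/d\tau>0$.

By Lemma \ref{l-lin} with $\beta=0$, every wave is nondegenerate among even periodic functions. By Lemma \ref{l-basic}, monotonicity in half a period persists under small perturbations. So the curve continues smoothly with $\ell$ as parameter. Applying Lemma \ref{l-lin} to $\partial_\ell\Phi$ gives $\partial_\ell u_\ell(0)>0$, and by \eqref{Xi0} also $a'(\ell)<0$.

The curve cannot stop at a finite $\ell$. Indeed, $u$ and $u^p$ have the same mean, which is then at most $1$. As $u=K*u^p$ and $K\in L^q$ for all $q<\infty$, we get local bounds for $u$ in every $L^q$, and then in $L^\infty$. Any limit has $u(0)>1$, so it is again a wave. Lemma \ref{l-long} now gives $a(\infty)=0$.

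Each $\gamma_\ell$ is a smooth Jordan curve. Its outward normal velocity is a positive multiple of $w'u'-wu''$, where $w=\partial_\ell u_\ell$, and this is positive by Lemma \ref{l-lin}. So the curves are strictly nested.

It remains to consider an odd periodic solution $w$ of $Dw=f'w$, with harmonic extension $W$. Choose $c$ so that $(W+cU_x)/\IM\zeta$ has maximum $0$ on the circle. As in Lemma \ref{l-basic}, this quotient must vanish identically. Thus $w=-cu'$.
\end{proof}

We put $u_{\ell_0}=1$ and $\gamma_{\ell_0}=\{(1,0)\}$, and denote by $\mathcal D_\ell$ the closed region bounded by $\gamma_\ell$. It is the disjoint union of the $\gamma_{\ell'}$ with $\ell_0\le\ell'\le\ell$.

For $\ell>\ell_0$ we have $G_\ell/\zeta\ne0$ and $\partial_x\arg G_\ell=\kappa>0$. Hence $G_\ell$ is a conformal map of $\overline{\mathbb D}$ onto a set $B_\ell$ which is starlike about $0$. We define
$$\mathcal F(a(\ell),g)=\Phi_\ell(G_\ell^{-1}(g)),\qquad \mathcal U_\ell(g)=\RE\mathcal F(a(\ell),g),\qquad g\in B_\ell.$$
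We also set $B_{\ell_0}=\{0\}$ and $\mathcal F(1,0)=1$. Let $\Xi$ be associated with $\partial_\ell\Phi_\ell$, and regard $\Xi$ and $S$ as functions of $(a,g)$. The chain rule gives
\begin{equation}\label{F}
\partial_g\mathcal F=\frac1S,\qquad \partial_\ell\,\mathcal U_\ell=-R<0,\qquad X:=\partial_a\mathcal F=\frac{\Xi}{\Xi|_{g=0}}.
\end{equation}

\begin{lemma}\label{l-F}
Fix $L>\ell_0$. The functions $X$ and $S$ extend continuously to $(a,g)=(1,0)$. There are $c,C>0$ such that, for $\ell\le L$ and $g\in B_\ell$,
$$\RE X\ge c,\qquad \IM(XS)\ge c,\qquad |X|+|S|+|X_g|\le C,\qquad |X_a|\le C|g|.$$
\end{lemma}

\begin{proof}
We first show that all derivatives of $\mathcal F$ stay bounded as $\ell\to\ell_0$. On the local curve, $k$ is even in $\tau$. By induction, the Taylor coefficient of $\tau^n$ in $v$ contains only $\cos jx$ with $j\le n$ and $n-j$ even. So the Taylor series of $a$, $\Phi$ and $G$ are formal power series in $\tau^2$ and $\tau\zeta$. Using that $f(v)$ has zero mean, their first terms are
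$$a=1-\tfrac p4\tau^2+\cdots,\qquad G=i(p-1)\tau\zeta+\cdots.$$
We invert these formal series. For each $n$ we obtain a polynomial $\mathcal P_n$ such that $\Phi-\mathcal P_n(a,G)$ is $\tau^n$ times a smooth function of $(\tau,\zeta)$. A derivative in $a$ or $g$ lowers the power of $\tau$ by at most two, which proves the assertion.

Since $X(a,0)=1$ and $B_\ell$ is starlike, we get $|X-1|+|X_a|\le C|g|$. In particular $X\to1$ as $\ell\to\ell_0$, and likewise $S\to i(p-1)$. The remaining bounds follow from Lemma \ref{l-lin} and compactness.
\end{proof}

\section{A global problem. Comparison with the branch}\label{s-glob}

Fix $0<m\le M$, and let $\mathcal H$ be the set of solutions with $m\le u\le M$. It is invariant under translations and compact for smooth local convergence. Uniformly in $\mathcal H$,
\begin{equation}\label{dec}
|G|\le C(1+y)^{-1},\qquad |G'|\le C(1+y)^{-2}.
\end{equation}
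Our first task is to show that \eqref{osc} can be solved. We begin on the boundary.

\begin{lemma}\label{l-trace}
There is $L_1$ such that $(u(x),u'(x))\in\mathcal D_{L_1}$ for all $u\in\mathcal H$ and $x\in\R$.
\end{lemma}

\begin{proof}
Harnack's gradient estimate for $U-m\geq 0$ gives $y|\Pi|\le\theta:=1-m/M$. Choose $\delta>0$ with $\delta/\sinh\delta>\theta$. By Lemma \ref{l-long}, on the line $ky=\delta$ we have $y|\Pi_\ell|\to\delta/\sinh\delta$ as $\ell\to\infty$. So we may fix a wave $u_*=u_{L_1}$ and a height $Y$ with $Y|\Pi_*(\cdot,Y)|>\theta$.

For $u\in\mathcal H$ and $0<\e\le1$ let $U_\e(z)=U(\e z)$, so that $\Pi_\e(z)=\e\Pi(\e z)$. We say that there is a \emph{contact} at $\e$ if
$$\Pi_\e(x,y)=\Pi_*(x',y)$$
for some $u\in\mathcal H$, $x,x'\in\R$ and $0\le y\le Y$. There is no contact with $y=Y$, because $y|\Pi_\e|\le\theta$. There is none for small $\e$, because $\Pi_*\neq0$.

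For small $y\geq0$, the curve $\Gamma_y=\Pi_*(\R,y)$ is a smooth Jordan curve which runs counterclockwise around $0$. If there is no contact for $\e<1$, then $\Pi(x,0)$ lies inside or on $\Gamma_0$. By \eqref{bd}, this is the assertion of the lemma.

Suppose instead that the least $\e$ with a contact, which exists by compactness, is smaller than $1$. Translating $u$, we may assume that $x=x'$. Call the contact point $z_0$.

\smallskip
\noindent{\it Case 1: $z_0$ is an interior point.} For a suitable $c>0$, the harmonic function $W=U_\e-cU_*$ vanishes at $z_0$ together with its gradient. It is not identically zero, since there is no contact at height $Y$. So $W_x-iW_y$ has a zero of some order $n\ge1$ at $z_0$, and $W=O(|z-z_0|^{n+1})$. Since
$$U_\e\,(\Pi_\e-\Pi_*)=W_x-iW_y-\Pi_*W,$$
the zero of $\Pi_\e-\Pi_*$ at $z_0$ is isolated and has degree $n$. It persists when $\e$ is slightly decreased, which contradicts minimality.

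\smallskip
\noindent{\it Case 2: $z_0$ is real.} By minimality, $\Pi_\e(x,y)$ lies inside or on $\Gamma_y$ for small $y$. Thus its signed distance to $\Gamma_y$ has a maximum at $z_0$.

Put $\eta=\partial_x(\Pi_\e-\Pi_*)(z_0)$. By \eqref{Pi}, $\partial_y(\Pi_\e-\Pi_*)(z_0)=i\eta$. The outward normal $\mathbf n$ to $\Gamma_0$ has the direction of $-i\partial_x\Pi_*$, and the maximum gives $\mathbf n\cdot\eta=0$ and $\mathbf n\cdot i\eta\le0$. These conditions mean that
$$\partial_x\Pi_\e=\lambda\,\partial_x\Pi_*\quad\text{at }z_0,\qquad\text{with }\lambda\ge1.$$
On the other hand, on $y=0$,
$$\partial_xQ_\e=(p-1)(Q_\e+\e)P_\e,\qquad \partial_xQ_*=(p-1)(Q_*+1)P_*.$$
Let $P+iQ$ be the common value at $z_0$, and note that $0<Q+\e<Q+1$. If $P\ne0$ we get $\lambda=(Q+\e)/(Q+1)<1$, a contradiction.

If $P=0$, both boundary curves are locally graphs of $Q$ over $P$. Their second derivatives at the contact point are
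$$\frac{(p-1)(Q+\e)}{\lambda\,\partial_xP_*}\qquad\text{and}\qquad\frac{(p-1)(Q+1)}{\partial_xP_*}.$$
The point is the top or the bottom of $\Gamma_0$, and the first curve bends strictly less than $\Gamma_0$. So it passes outside $\Gamma_0$, which is again a contradiction.
\end{proof}

\begin{lemma}\label{l-jet}
Choose $L>L_1$ with $a(L)<m$. For every $u\in\mathcal H$ and every $z$ with $y\geq0$, there is a unique $\ell(z)\in[\ell_0,L]$ such that
$$G(z)\in B_{\ell(z)},\qquad U(z)=\mathcal U_{\ell(z)}(G(z)).$$
The function $\ell(z)$ is continuous.
\end{lemma}

\begin{proof}
By \eqref{jensen}, the pair $(U,G)$ takes values in
$$\mathcal C=\{(t,g):t>0,\ \IM g\ge f(t)\}.$$
For fixed $g$, the section $\mathcal C_g=\{t:(t,g)\in\mathcal C\}$ is an interval. Its right endpoint $t_+(g)$ is the larger root of $f(t)=\IM g$. We call \emph{leaf} $\ell$ the graph of $\mathcal U_\ell$ over $B_\ell$.

\smallskip
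\noindent{\it Step 1. The leaves are ordered.} By \eqref{F}, the map $(\ell,\zeta)\mapsto(U_\ell,G_\ell)$ has nonzero Jacobian on $(\ell_0,\infty)\times\overline{\mathbb D}$. It sends $|\zeta|<1$ into the interior of $\mathcal C$ and $|\zeta|=1$ into the boundary $\IM g=f(t)$. So it is a local homeomorphism into $\mathcal C$. It is injective on $|\zeta|=1$, because the curves $\gamma_\ell$ are disjoint Jordan curves.

Fix $g\ne0$. Along any lift of the segment $\mathcal C_g\times\{g\}$, the parameter $\ell$ strictly decreases as $t$ increases. It stays away from $\ell_0$, since $B_\ell$ shrinks to $0$. Hence every lift continues up to $t_+(g)$, and by uniqueness of lifts there is at most one maximal lift. Towards smaller $t$, it continues until $\mathcal C_g$ is exhausted or $\ell\to\infty$. For $g=0$ we simply have $\mathcal U_\ell(0)=a(\ell)$.

In particular, $\mathcal U_\ell(g)$ is strictly decreasing in $\ell$ wherever it is defined. This gives uniqueness, and continuity then follows by compactness. Now let
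$$\mathcal K=\{g:\IM g\geq\min f,\ (t_+(g),\RE g)\in\mathcal D_{L_1}\}.$$
If $g\in\mathcal K$, then $(t_+(g),g)$ lies on a leaf $\ell\le L_1$. Therefore every point $(t,g)\in\mathcal C$ with $g\in\mathcal K$ lies on a leaf $\ell<L$, unless $g\in B_L$ and $t\le\mathcal U_L(g)$.

\smallskip
\noindent{\it Step 2. The function $G$ takes values in $\mathcal K$.} Let $g=u'+if(u)$ be a boundary value of $G$. If $u=t_+(g)$, then $g\in\mathcal K$ by Lemma \ref{l-trace}.

Otherwise $u<t_+(g)<1$. Write $(u,-|u'|)=(u_\ell,u_\ell')(x_1)$ with $\ell\le L_1$ and $x_1\in(0,\ell]$. There is $x_2\in(0,x_1)$ with $u_\ell(x_2)=t_+(g)$. As $\sigma<0$, the modulus $|G_\ell|$ decreases on $(0,\ell)$, and so $|u_\ell'(x_2)|>|u'|$. Again $g\in\mathcal K$.

The set $\mathcal K$ is compact and its horizontal sections are intervals, so its complement is connected. By Runge's theorem it is polynomially convex. Applying the maximum principle to polynomials in the bounded function $G$ proves the claim.

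\smallskip
\noindent{\it Step 3. The function $\varphi=U-\mathcal U_L(G)$ is positive wherever $G\in B_L$.} This holds on $y=0$ by Lemma \ref{l-trace} and Step 1. It holds for large $y$, uniformly in $\mathcal H$, by \eqref{dec} and $a(L)<m$.

It also holds if $y>0$ and $G\in\partial B_L$. Indeed, $\mathcal U_L(G)$ is then a root of $f(t)=\IM G$, and $(\mathcal U_L(G),\RE G)\in\gamma_L$. By Step 2 this root is not $t_+(G)$. So it is the left endpoint of $\mathcal C_G$, and $\varphi>0$ by \eqref{jensen}.

Suppose that $\varphi\le0$ somewhere. By compactness, its infimum over all points and all $u\in\mathcal H$ is attained. At the minimum point, $y>0$ and $G$ is interior to $B_L$. But $\varphi$ is harmonic where these two conditions hold. So it remains constant as we move vertically upwards, until we meet one of the cases above. This contradiction proves Step 3, and the lemma follows.
\end{proof}

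We also need a Liouville theorem for oblique problems.

\begin{lemma}\label{l-liouville}
Let $b$ be $C^2$ in $y>0$ and $C^1$ in $y\ge0$. Assume that $|b|\le C\log(2+|z|)$ and
$$|\Delta b|\le C(1+y)^{-2}|\nabla b|\quad\text{for }y>0,\qquad |b_y|\le C|b_x|\quad\text{for }y=0.$$
Then $b$ is constant.
\end{lemma}

\begin{proof}
Let $A=2C+3$, $N=4Ae^{2C}$ and $r\ge1$. On $[-Nr,Nr]\times[0,r]$ define
$$\Psi=\psi(y)-\frac{x^2}{N^2r^2},\qquad \psi(0)=\frac12,\qquad \psi'(y)=\frac{A}{Nr}\Big(1+\frac yr\Big)e^{2Cy/(1+y)}.$$
Then $\frac12\le\psi\le1$ and $\Psi_y>\max\{1,C\}|\Psi_x|$. Moreover,
$$\Delta\Psi\ge\frac A{Nr^2}-\frac2{N^2r^2}+\frac{2C\psi'}{(1+y)^2}>\frac{C|\nabla\Psi|}{(1+y)^2}.$$

Let $\mathcal Q_r=[-r,r]\times[0,r]$, and let $o$ be the oscillation of $b$ on $\mathcal Q_{2Nr}$. One of the functions $b-\inf_{\mathcal Q_{2Nr}}b$ and $\sup_{\mathcal Q_{2Nr}}b-b$ is at least $o/2$ at $z=ir$. Call it $v$. It solves a linear equation with drift $O(1/y)$. So the interior Harnack inequality gives $v\ge c\,o$ on $[-Nr,Nr]\times\{r\}$, with $c$ independent of $r$.

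The function $v-c\,o\,\Psi$ is nonnegative on the top and the sides of $[-Nr,Nr]\times[0,r]$. By the strict inequalities for $\Psi$, it has no negative minimum inside or on the bottom. Hence $v\ge c\,o/4$ on $\mathcal Q_r$, that is,
$$\operatorname{osc}_{\mathcal Q_r}b\le(1-c/4)\operatorname{osc}_{\mathcal Q_{2Nr}}b.$$
A nonconstant $b$ would therefore grow like a positive power of $r$.
\end{proof}

\begin{lemma}\label{l-positive}
A nonconstant bounded solution with $\inf u>0$ is a translate of some $u_\ell$.
\end{lemma}

\begin{proof}
By Lemma \ref{l-jet}, the function $a=a(\ell(z))$ and a real function $b$ satisfy \eqref{osc}. They are smooth for $y>0$, by \eqref{jensen} and the implicit function theorem. In this proof $X$ and $S$ denote the functions of Lemma \ref{l-F} evaluated at $(a(z),G(z))$. They are continuous on $y\ge0$.

Differentiating \eqref{osc} gives
\begin{equation}\label{key}
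X\,da+i\,db=\mathcal T\,dz,\qquad \mathcal T=G-G'/S.
\end{equation}
It follows that
\begin{equation}\label{grad}
(\RE X)(a_x-ia_y)=\mathcal T,\qquad (\RE X)(b_y+ib_x)=\overline X\mathcal T.
\end{equation}
Hence $b$ is $C^1$ up to the boundary. By \eqref{dec}, $|\nabla a|+|\nabla b|\le C/(1+y)$, and so $|b|\le C\log(2+|z|)$.

The $d\bar z$ component of \eqref{key} reads $a_{\bar z}=-ib_{\bar z}/X$. Since $a_{z\bar z}$ is real,
$$\RE(1/X)\,\Delta b=4\RE\big(b_{\bar z}X_z/X^2\big).$$
By Lemma \ref{l-F}, $|\nabla X|\le C|G'|+C|G||\nabla a|\le C(1+y)^{-2}$. This gives the interior inequality of Lemma \ref{l-liouville}.

At a real point $x$, the pair $(U,G)$ lies on the boundary of $\mathcal C$. So there is $x'$ such that $u(x)=u_\ell(x')$ and $u'(x)=u_\ell'(x')$, where $\ell=\ell(x)$. By \eqref{bd},
\begin{equation}\label{real}
S\mathcal T=G_\ell'(x')-G'(x)=u_\ell''(x')-u''(x)\in\R.
\end{equation}
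By \eqref{grad}, $b_y+ib_x$ is then a real multiple of $\overline{XS}$. Since $\IM(XS)\ge c$, we obtain $|b_y|\le C|b_x|$ on $y=0$.

Lemma \ref{l-liouville} shows that $b$ is constant. Then $\mathcal T=0$, and $\ell$ is a constant larger than $\ell_0$. By \eqref{real}, $(u,u')$ runs along $\gamma_\ell$ with the same velocity field as $(u_\ell,u_\ell')$. The proof is complete.
\end{proof}

\section{Solutions with zero infimum}\label{s-zero}

\begin{lemma}\label{l-decay}
A positive bounded solution with $\inf u=0$ satisfies $u\le C/(1+x^2)$.
\end{lemma}

\begin{proof}
We use a form of the Hamiltonian of Cabr\'e and Sol\`a-Morales \cite{CS}. Let $A_\pm=\int_0^\infty e^{-\mu t}u^p(x\pm t)\,dt$. By \eqref{K},
$$u=\int(A_++A_-)\,d\nu,\qquad u'=\int\mu(A_+-A_-)\,d\nu,\qquad (A_+A_-)'=u^p(A_+-A_-).$$
So the quantity
$$E=\frac{u^{p+1}}{p+1}-\int\mu A_+A_-\,d\nu$$
does not depend on $x$. By dominated convergence, it is preserved under local limits of translates. If $\inf u=0$, one such limit is $0$, and hence $E=0$.

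By contrast, $E<0$ for any solution with infimum $m>0$. To see this, we may pass to a limit and assume that the infimum is attained. Then $f(m)\le0$, so $m\le1$. At the minimum point, $(A_+-m^p/\mu)(A_--m^p/\mu)\ge0$ gives
$$\int\mu A_+A_-\,d\nu\ge m^{p+1}-\tfrac12m^{2p}\ge\tfrac12m^{p+1}.$$

Let $Z=\{u^{p-1}\ge1/2\}$. Then $(D+\frac12)u\le u^p1_Z$, and therefore
\begin{equation}\label{tail}
u(x)\le\int_ZK\Big(\frac{x-t}2\Big)u^p(t)\,dt.
\end{equation}
We claim that the bounded components of $\R\setminus Z$ have uniformly bounded length. Translate one of them to $(-d,d)$, assume $d\ge1$, and put $J=\int_{|t|\ge d}u^p|t|^{-3}dt$. By \eqref{tail}, $u(0)\le C/d$. Splitting the integral at $|t|=J^{-1/2}$ also gives $u(0)\le CJ^{1/2}$.

Since $u$ is Lipschitz, the integrals of $u^p$ over $(d-1,d)$ and $(-d,1-d)$ are at least $c$. From $E=0$ we obtain
$$\frac{u(0)^{p+1}}{p+1}=\iint_{t<0<t'}|K'(t'-t)|u^p(t)u^p(t')\,dt\,dt'\ge cJ\ge c\,u(0)^2.$$
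So $u(0)\ge c$ and $d\le C$, as claimed.

If $Z$ were unbounded, some limit $v$ of translates of $u$ would satisfy $v^{p-1}\ge1/2$ somewhere in every interval of a fixed length. Then $v=K*v^p$ would have positive infimum, which contradicts $E=0$. So $Z$ is bounded, and \eqref{tail} gives the lemma.
\end{proof}

We now quote the following facts about a positive solution $u\in H^{1/2}(\R)$ of \eqref{eq}. Put $H_\alpha=D+1-\alpha u^{p-1}$.
\begin{itemize}
\item[(a)] After a translation, $u$ is even and strictly decreasing in $(0,\infty)$. It belongs to $H^2(\R)$ and is comparable to $(1+x^2)^{-1}$ \cite[Proposition 3.1]{FLS}.
\item[(b)] $H_p\ge0$ on odd functions \cite[Theorem 1.1]{FW}.
\item[(c)] If $\alpha>0$ and the second even eigenvalue of $H_\alpha$ lies below the essential spectrum, its eigenfunction changes sign exactly once in $(0,\infty)$ \cite[Theorem 2]{FLS}.
\item[(d)] If $H_p$ has Morse index one, then $u$ is a translate of $u_\infty$ \cite[Theorem 4]{FLS}.
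\end{itemize}
For $p<3$ the next lemma is contained in \cite{JZZ}. Its last step follows the orthogonality argument of \cite{FL}, with a different test function.

\begin{lemma}\label{l-ground}
Every positive solution in $H^{1/2}(\R)$ is a translate of $u_\infty$.
\end{lemma}

\begin{proof}
Take $u$ even. We first prove that $h/u^p$ is nondecreasing in $(0,\infty)$. In the quadrant $x,y>0$ we have $P<0$. Also $Q+1>0$, because $U-U_y$ is the harmonic extension of $u^p$. The function
$$\Psi=Q_x-(p-1)(Q+1)P$$
vanishes on both sides of the quadrant.

It also tends to $0$ at infinity. For $y\to\infty$ this follows from the interior estimates for positive harmonic functions. For $x_n\to\infty$, by (a) a subsequence of $U(x_n+\cdot,\cdot)/u(x_n)$ converges, smoothly up to $y=0$, to a positive harmonic function $W$. The function $W-W_y\ge0$ vanishes on $y=0$, so it equals $cy$. Hence $W=c(1+y)+e^y\phi(x)$ with $\phi''+\phi=0$. Positivity forces $\phi=0$, and so $\Psi\to0$.

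The operator $\mathcal L=\Delta+2\nabla\log U\cdot\nabla$ annihilates $P$ and $Q$. By \eqref{Pi}, $\nabla P\cdot\nabla Q=-|\Pi|^2Q_x$. Therefore
$$\mathcal L\Psi=-2p\,\nabla P\cdot\nabla Q=2p|\Pi|^2Q_x<2p|\Pi|^2\Psi.$$
So $\Psi$ has no negative minimum, and $\Psi_y\ge0$ on $y=0$. There \eqref{Pi} and \eqref{bd} give $h/u^p=Q_y/u^{p-1}+(p-1)Q$. Differentiating, we find $(h/u^p)'=\Psi_y/u^{p-1}\ge0$.

Now $\langle H_pu,u\rangle<0$. By (b) and (d), it suffices to show that $H_p$ does not have two negative even eigenvalues. Suppose it does. Since $u>0$ is the first eigenfunction of $H_1$, with eigenvalue $0$, there is $\alpha\in(1,p)$ for which $0$ is the second even eigenvalue of $H_\alpha$. Its eigenfunction $w$ is orthogonal to
$$H_\alpha u=(1-\alpha)u^p\qquad\text{and}\qquad H_\alpha f(u)=-u^p\big(h/u^p-(p-\alpha)Q\big).$$
Here we used $Df(u)=D^2u=-u''$. The last bracket is strictly increasing in $(0,\infty)$. So some combination of these two functions changes sign exactly where $w$ does, by (c). This contradicts orthogonality.
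\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
Let $u$ be a nonconstant bounded solution. Then $u>0$. If $\inf u>0$ we apply Lemma \ref{l-positive}, and $2\ell$ is the minimal period of $u$. If $\inf u=0$, Lemma \ref{l-decay} gives $u\in L^2$ and $Du=f(u)\in L^2$. Then Lemma \ref{l-ground} applies.
\end{proof}

\section{Some consequences}\label{s-ex}

The bounded solutions of \eqref{eq} have the phase portrait of the local equation.

\begin{corollary}
As $\ell\to\infty$, $u_\ell\to u_\infty$ locally uniformly. Every bounded solution of \eqref{eq} satisfies $0\le u\le u_\infty(0)$. It is uniquely determined, among bounded solutions, by the pair $(u(0),u'(0))$.
\end{corollary}

\begin{proof}
By Lemma \ref{l-long} and the bootstrap in the proof of Theorem \ref{th-branch}, the functions $u_\ell$ are uniformly bounded. Any local limit is even, integrable and larger than $1$ at the origin. So it equals $u_\infty$, and $u_\ell(0)$ increases to $u_\infty(0)$.

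Since the curves $\gamma_\ell$ are strictly nested, the curve $(u_\infty,u_\infty')$ lies outside every $\mathcal D_\ell$. It is traversed injectively, because Hopf's lemma gives $u_\infty'<0$ in $(0,\infty)$. Now apply Theorem \ref{th-main}.
\end{proof}

Next we return to the problem studied in \cite{BGQ},
\begin{equation}\label{bgq}
(-\Delta)^{1/2}u=\lambda u+|u|^{p-1}u\quad\text{in }\R,\qquad\lambda<0.
\end{equation}
A nonconstant positive $2\pi$-periodic solution was found there for large $|\lambda|$, by constrained minimization. We can now count all such solutions.

\begin{corollary}
Up to translations, \eqref{bgq} has exactly $\lceil(p-1)|\lambda|\rceil-1$ nonconstant positive $2\pi$-periodic solutions. There is one of minimal period $2\pi/n$ for each integer $n$ with $1\le n<(p-1)|\lambda|$. Moreover, the minimizer of
$$\int_0^{2\pi}\big(|D^{1/2}u|^2+|\lambda|u^2\big)\qquad\text{subject to}\qquad\int_0^{2\pi}|u|^{p+1}=1$$
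among $2\pi$-periodic functions is unique up to sign and translations.
\end{corollary}

\begin{proof}
The count follows from Theorem \ref{th-main} and the scaling $u(x)=|\lambda|^{1/(p-1)}v(|\lambda|x)$. A minimizer is a multiple of a positive solution. By \cite[Theorem 1.1]{CCM}, after a translation it is even and monotone in $(0,\pi)$. So it is constant or it corresponds to $n=1$. If $(p-1)|\lambda|\le1$, only the constant exists. Otherwise the second variation at the constant is negative in the direction $\cos x$.
\end{proof}

\begin{remark}{\rm
The case $(p-1)|\lambda|\le1$ belongs to the uniqueness results for harmonic functions in a ball discussed in \cite{GW}, and we claim no novelty for it.}
\end{remark}

\begin{remark}{\rm
Let $p$ be an even integer and $c>0$. Travelling waves $\psi=\phi(x-ct)$ of $\psi_t+(\psi^p-D\psi)_x=0$, with zero constant of integration, solve $D\phi+c\phi=\phi^p$. Theorem \ref{th-main} lists all the bounded ones. For odd $p$, and in particular for the modified Benjamin--Ono equation, it lists all the nonnegative bounded ones.}
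\end{remark}

\end{document}
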